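\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\mo}{\mathrm{mod}\,}
\newcommand{\ind}{\mathrm{ind}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\KG}{KG}
\DeclareMathOperator{\ql}{ql}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Module categories with nilpotent infinite radical]{The structure of module categories with nilpotent infinite radical}
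\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kerner and Skowro\'nski that a finite-dimensional algebra over an algebraically closed field is domestic if the infinite radical of its module category is nilpotent. In fact, the infinite radical is nilpotent precisely when the algebra is domestic and its Auslander-Reiten quiver is almost periodic. We also show that a representation-infinite algebra with these properties has Krull-Gabriel dimension two, and that almost all of its Auslander-Reiten components are stable tubes of rank one.
\end{abstract}
\maketitle

\section{Introduction and the main results}

In this paper $K$ is an algebraically closed field, and all algebras are basic, indecomposable and finite-dimensional over $K$. Given an algebra $A$, we write $\mo A$ for the category of finite-dimensional right $A$-modules, $\ind A$ for its subcategory of indecomposable modules, and $D=\Hom_K(-,K)$. The nonisomorphisms in $\ind A$ generate the radical $\rad_A$ of $\mo A$, and the ideal $\rad_A^\infty=\bigcap_{i\geq1}\rad_A^i$ is called the infinite radical. Its powers measure the distance of $A$ from finite representation type. Indeed, $A$ has finite type as soon as $\rad_A^\infty=0$ \cite{Au}, or even $(\rad_A^\infty)^2=0$ \cite{CMMS1}, and the algebras with $(\rad_A^\infty)^3=0$ were studied in \cite{CMMS2}.

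The Auslander-Reiten quiver $\Gamma_A$, with its translation $\tau_A=D\mathrm{Tr}$, describes $\mo A$ only modulo $\rad_A^\infty$. It is therefore a basic problem to understand how the size of this ideal is related to the shape of $\Gamma_A$ and to the representation type of $A$. A component of $\Gamma_A$ is called generalized standard if $\rad_A^\infty$ vanishes on it. Skowro\'nski \cite{S1} showed that such a component is almost periodic, which means that only finitely many of its $\tau_A$-orbits are nonperiodic. Malicki and Skowro\'nski \cite{MS} determined the structure of these components. They also proved that an algebra with a separating family of components is generically tame exactly when the whole quiver $\Gamma_A$ is almost periodic, and generically finite exactly when almost all components are stable tubes of rank one \cite[Theorem 1.10 and Corollary 1.11]{MS}. We are interested here in arbitrary algebras, with no assumption on the components.

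By Drozd's theorem \cite{Dr}, an algebra is either wild or tame. In the tame case the indecomposable modules of each dimension lie, up to finitely many exceptions, in finitely many one-parameter families. If a single finite collection of families, together with their self-extensions, serves for all dimensions, then $A$ is called domestic. In 1991 Kerner and Skowro\'nski \cite{KS} proved that an algebra with nilpotent infinite radical is tame, and conjectured that it is domestic. The conjecture was confirmed for standard self-injective algebras \cite{KS}, cycle-finite algebras \cite{S2}, strongly simply connected algebras \cite{S3} and special biserial algebras \cite{Sc1}. Our first main result establishes it in general.

\begin{thm}\label{thm1}
Let $A$ be an algebra such that $\rad_A^\infty$ is nilpotent. Then $A$ is domestic.
\end{thm}

The converse fails, by examples of Schr\"oer \cite{Sc1}. The second main result identifies the missing condition.

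\begin{thm}\label{thm2}
For an algebra $A$ the following statements are equivalent:
\begin{enumerate}
\item $\rad_A^\infty$ is nilpotent.
\item $A$ is domestic and $\Gamma_A$ is almost periodic.
\end{enumerate}
\end{thm}

Let $\cF$ be the abelian category of finitely presented functors $\mo A\to\mo K$. Put $\cF_{-1}=0$, and let $\cF_n$ consist of the functors having finite length in $\cF/\cF_{n-1}$. The least $n$ with $\cF_n=\cF$, if there is one, is the Krull-Gabriel dimension $\KG(A)$ \cite{Ge}. Prest conjectured that every domestic algebra has finite Krull-Gabriel dimension, and conversely (see \cite{Pr}). Schr\"oer \cite{Sc1} conjectured that this dimension is determined by the transfinite powers of $\rad_A$. In the first nontrivial case his conjecture says that a representation-infinite algebra has $\KG(A)=2$ if and only if $\rad_A^\infty$ is nilpotent. Krause \cite{Kr} proved that the existence of $\KG(A)$ forces a transfinite power of $\rad_A$ to vanish. Implications in the opposite direction have been obtained for special classes of algebras; see for instance \cite{Sa,S4}. The next theorem contains such an implication for all algebras.

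\begin{thm}\label{thm3}
Let $A$ be a representation-infinite algebra satisfying the equivalent conditions of Theorem \ref{thm2}. Then the following statements hold.
\begin{enumerate}
\item $\KG(A)=2$.
\item Every regular component of $\Gamma_A$ is a stable tube, and all but finitely many of these tubes have rank one.
\end{enumerate}
\end{thm}

In particular, domestic algebras with almost periodic Auslander-Reiten quiver have finite Krull-Gabriel dimension. For the algebras considered in \cite{MS} we obtain the following consequence.

\begin{cor}\label{cor4}
Assume that all components of $\Gamma_A$ are generalized standard, or that $\Gamma_A$ has a separating family of components. Then $A$ is domestic if and only if $\rad_A^\infty$ is nilpotent, and in this case $\KG(A)\leq2$.
\end{cor}

We do not settle Prest's conjecture for domestic algebras with infinitely many nonperiodic $\tau_A$-orbits. The proofs use that $K$ is algebraically closed.

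The proof of Theorem \ref{thm1} has two steps. We first show that nilpotency makes $\Gamma_A$ almost periodic. Then we tie each stable tube to a nonregular component by a finitely presented functor, and deduce that the characters of the generic modules span a finite-dimensional space. Several tools come from earlier work. The theory of characters is due to Crawley-Boevey \cite{CB3,CB4}. Counting modules together with a nilpotent endomorphism, as in Proposition \ref{socle}, goes back to Kac \cite{Ka}. Ladders like those of Section \ref{sec3} appear in the work of Liu \cite{L1} and Ringel \cite{Ri}.

Section \ref{sec2} collects the background and proves auxiliary results on tame algebras. Almost periodicity is established in Section \ref{sec3} and Theorem \ref{thm1} in Section \ref{sec4}. The remaining results are proved in Section \ref{sec5}. Our general references are \cite{ASS,ARS,Pr}.

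\section{Preliminary results}\label{sec2}

We abbreviate $J=\rad_A^\infty$, $\tau=\tau_A$, $|X|=\dim_KX$, $[X,Y]=\dim_K\Hom_A(X,Y)$ and $s(X)=|\soc X|$. Note that $|X|\leq|A|\,s(X)$. Since $J(X,Y)=\rad_A^n(X,Y)$ for large $n$, the following facts hold for $X$ and $Y$ in $\ind A$.
\begin{itemize}
\item[(R1)] If $\Gamma_A$ has no path of positive length from $X$ to $Y$, then $\rad_A(X,Y)=J(X,Y)$.
\item[(R2)] If $u:X\to E$ is left almost split, then $J(X,Y)=J(E,Y)u$. The dual statement holds for right almost split maps.
\end{itemize}

Let $W$ be in $\ind A$, and let $E\to W$ be minimal right almost split. For a function $\varphi$ on $\ind A$, extended additively to direct sums, put
\[ \partial\varphi(W)=\varphi(W)-\varphi(E)+\varphi(\tau W). \]
We call $\varphi$ \emph{additive} at $W$ if $\partial\varphi(W)=0$. A functor $F$ in $\cF$ has a resolution
\[ 0\to\Hom_A(U_2,-)\to\Hom_A(U_1,-)\to\Hom_A(U_0,-)\to F\to0, \]
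where $U_2$ is the cokernel of a map $U_0\to U_1$. Therefore
\begin{equation}\label{cW}
|F(Z)|=\sum_{W}c_W(F)\,[W,Z],
\end{equation}
where the integer $c_W(F)$ vanishes unless $W$ is an indecomposable summand of some $U_i$. Applying $\partial$ gives $c_W(F)=\partial|F|(W)$. The \emph{support} of $F$ is the set of $Z$ in $\ind A$ with $F(Z)\neq0$. It is finite exactly when $F$ has finite length.

A \emph{character} is a function $\chi:\cF\to\NN$ which is additive on short exact sequences. We write $\chi(W)$ for $\chi(\Hom_A(W,-))$, so that $\chi(F)=\sum_Wc_W(F)\chi(W)$. Let $M$ be an indecomposable module of finite length over $\End_A(M)$. It defines a character $\chi_M$, with $\chi_M(W)$ the length of $\Hom_A(W,M)$ over $\End_A(M)$. If $M$ is infinite-dimensional, it is called \emph{generic}. Crawley-Boevey \cite{CB3,CB4} proved that the characters $\chi_M$ are linearly independent, and that every character is a finite sum of them.

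Let $\cS$ be the Serre subcategory of those $F$ in $\cF$ with $\chi_G(F)=0$ for all generic $G$. For finite-dimensional $M$, the character $\chi_M$ is nonzero on the simple functor at $M$. Hence:
\begin{itemize}
\item[(C)] A character which vanishes on the simple functors is a sum of characters of generic modules. In particular, it vanishes on $\cS$.
\end{itemize}

We need the following results of Crawley-Boevey \cite{CB1,CB2}.

\begin{prop}\label{tame}
Let $A$ be a tame algebra.
\begin{enumerate}
\item In each dimension, all but finitely many modules in $\ind A$ lie in stable tubes of rank one.
\item Let $G$ be generic. Then $\End_A(G)/\rad\End_A(G)\cong K(x)$. There are pairwise nonisomorphic indecomposable modules $M_\lambda$ of equal dimension, indexed by almost all $\lambda\in K$, such that each $W$ in $\mo A$ satisfies $\chi_G(W)=[W,M_\lambda]$ for almost all $\lambda$.
\item $A$ is domestic if and only if it has only finitely many generic modules.
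\end{enumerate}
\end{prop}

Here $G$ is the generic fibre of the family $(M_\lambda)$, and the equality in (ii) comes from generic freeness. It follows that $\chi_G(F)=|F(M_\lambda)|$ for almost all $\lambda$, and that $\chi_G$ is additive on all almost split sequences. By (i), a component contains only finitely many of the $M_\lambda$. So, for tame $A$, \emph{every functor in $\cF$ supported on finitely many components belongs to $\cS$.}

The next estimate controls the growth of $\tau$-orbits.

\begin{prop}\label{socle}
Let $A$ be a tame algebra, $S$ a simple module, and $X$ a module in $\ind A$ with $(\rad\End_A(X))^L=0$. Then
\[ [S,\tau X]\leq[S,X]+2\sqrt L. \]
\end{prop}

\begin{proof}
Put $u=[S,X]$ and $w=[S,\tau X]=\dim_K\Ext_A^1(X,S)$. Let $\mathcal I_e$ be the variety of $A[t]$-module structures on $K^e$, that is, of $A$-module structures together with an endomorphism. Since $A$ is tame, finitely many families of dimension at most $e$ meet all $\mathrm{GL}_e$-orbits of $A$-module structures on $K^e$. The automorphism group of a module has the same dimension as its endomorphism algebra. Hence
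\[ \dim\mathcal I_e\leq e^2+e. \]

Fix $m,n\geq1$. Consider the $A[t]$-module $V=S\otimes(K[t]/(t^L))^m$, and put $v=mL$, $x=n|X|$, $e=v+x$. For $\psi\in\rad\End_A(X^n)$, let $X_\psi$ be $X^n$ with $t$ acting as $\psi$. Note that $\psi^L=0$. Let $\mathcal Y\subseteq\mathcal I_e$ consist of the block triangular structures with submodule $V$ and quotient $X_\psi$, for some $\psi$.

For fixed $\psi$, the off-diagonal block consists of a cocycle $\zeta$ for $\Ext_A^1(X^n,V)$ and a linear map $\eta:X^n\to V$ with coboundary $t\zeta-\zeta\psi$. Thus the class of $\zeta$ runs through the kernel of $t-\psi$ on
\[ \Ext_A^1(X^n,S)\otimes(K[t]/(t^L))^m. \]
Since $\psi^L=0$, the cokernel of this operator has dimension $mnw$, and so has its kernel. The coboundaries form a space of dimension $vx-[X^n,V]$, and $\eta$ is determined by $\zeta$ up to $\Hom_A(X^n,V)$. Therefore
\[ \dim\mathcal Y=n^2([X,X]-1)+vx+mnw. \]

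Consider the fibre of the action map $\mathrm{GL}_e\times\mathcal Y\to\mathcal I_e$ over a point $E$ of its image. An element $g$ occurring in this fibre restricts to an $A[t]$-monomorphism $V\to E$. It also induces an $A$-isomorphism $X^n\to E/gV$. These two maps determine $g$ up to a linear map $X^n\to V$. As $E$ is an extension of some $X_\psi$ by $V$, we have $\dim\Hom_{A[t]}(V,E)\leq m^2L+mnu$. So the fibre has dimension at most
\[ m^2L+mnu+n^2[X,X]+vx. \]
Comparing dimensions gives $mn(w-u)\leq n^2+m^2L+e$. Now $e$ is linear in $(m,n)$. Letting $m,n\to\infty$ with $n/m\to\sqrt L$, we obtain $w-u\leq2\sqrt L$.
\end{proof}

A module $X$ in $\ind A$ is \emph{left stable} if its $\tau$-orbit contains no projective module, and \emph{stable} if the orbit contains no injective module either. A \emph{left stable component} is a component of the full subquiver of $\Gamma_A$ on the left stable modules. If it contains a periodic module, then all its modules are periodic, and it is finite or of the form $\ZZ\mathbb A_\infty/(\tau^r)$ \cite{HPR}.

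Suppose that $Z$ is left stable and that there is an arrow $\tau^{-n}P\to Z$ with $P$ projective. Then $\tau^{n+1}Z$ is a summand of $\rad P$. This observation and its dual have three consequences.
\begin{itemize}
\item Only finitely many $\tau$-orbits are adjacent to nonstable orbits.
\item The nonregular components of $\Gamma_A$ contain only finitely many left stable components.
\item If $X$ is left stable and nonperiodic, then all immediate predecessors of $\tau^tX$ are left stable for large $t$.
\end{itemize}

A \emph{left Euclidean end} is a full translation subquiver $\NN\Delta=\bigcup_{t\geq0}\tau^t\Delta$ of $\Gamma_A$ which is closed under predecessors, where $\Delta$ is an acyclic Euclidean quiver. We call $\Delta$ its \emph{border}. Right Euclidean ends are defined dually.

Let $p,q\geq1$. A \emph{cylinder} is a family of indecomposable modules $X_{ij}$, indexed by the pairs of integers with $pj\geq qi$, which has two properties. First, $X_{ij}\cong X_{i'j'}$ exactly when $(i'-i,j'-j)\in\ZZ(p,q)$. Second, there is an almost split sequence
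\begin{equation}\label{mesh}
0\to X_{ij}\to X_{i+1,j}\oplus X_{i,j+1}\to X_{i+1,j+1}\to0
\end{equation}
whenever the four modules are defined. The \emph{border} of the cylinder consists of the finitely many modules $X_{ij}$ with $pj-qi<p+q$.

By a stable tube we always mean a component of $\Gamma_A$. A stable tube of rank $r$ is a cylinder with $p=q=r$. Its mouth consists of the $X_{ii}$, and \eqref{mesh} also holds for $i=j$ with $X_{i+1,i}=0$.

\begin{prop}\label{shape}
Let $A$ be a tame algebra and $\Gamma$ a left stable component without periodic modules.
\begin{enumerate}
\item Suppose that $\Gamma$ has finitely many $\tau$-orbits. Then it is not a regular component of $\Gamma_A$, and there is a left Euclidean end or a cylinder containing $\tau^tX$ for each $X$ in $\Gamma$ and all large $t$.
\item Suppose that $\Gamma$ has infinitely many $\tau$-orbits. Then it contains pairwise nonisomorphic, nonsimple, stable modules $X_{ij}$, $i\leq j$, with $\tau X_{ij}=X_{i-1,j-1}$ and with almost split sequences \eqref{mesh} for $i<j$. They can be chosen so that no $X_{i0}$ lies on an oriented cycle of $\Gamma_A$.
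\end{enumerate}
\end{prop}

\begin{proof}
Proposition \ref{socle} with $L=|X|$ gives a constant $c$ such that $s(\tau X)\leq s(X)+c\sqrt{s(X)}$ for all $X$ in $\ind A$. Hence $|\tau^tX|=O(t^2)$.

For orbits $x,y$ in $\Gamma$, with representatives $X_x$ and $X_y$, let $a_{xy}$ be the number of summands from $y$ in the middle term of the almost split sequence ending in $\tau^tX_x$, for large $t$. These symmetric numbers define the orbit graph of $\Gamma$. Take a finite full subgraph, with spectral radius $\rho$ and corresponding nonnegative eigenvector $(p_x)$, and put
\[ \sigma_T=\sum_xp_x\sum_{t=0}^T|\tau^tX_x|. \]
Adding up dimensions in the almost split sequences gives constants $e$ and $c'$ with $2\sigma_{T+1}\geq\rho\,\sigma_{T-e}-c'$ for large $T$. Since $\sigma_T$ is unbounded and grows polynomially, we get $\rho\leq2$.

Suppose that $\Gamma$ contains an oriented cycle. By \cite[Section 2]{L2}, it has finitely many orbits, represented by modules $Z_1,\dots,Z_m$, and contains a sectional path $\cdots\to Z_3\to Z_2\to Z_1$ with $Z_{l+m}=\tau^rZ_l$ for some $r>m$. This path yields a cycle through all vertices of the orbit graph. Since $\rho\leq2$, there are no further edges. Using the rule $Z_{l+m}=\tau^rZ_l$, we can form the modules $\tau^{-j}Z_{j-i}$ whenever $(r-m)j-ri$ is large. After a shift of the indices they form a cylinder with $p=r-m$ and $q=r$.

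Suppose now that $\Gamma$ has no oriented cycle. By \cite[Section 3]{L2}, it embeds in $\ZZ\Delta$ for an acyclic quiver $\Delta$ whose underlying graph is the orbit graph. If $\Delta$ is finite, then $\Gamma$ contains a copy of $\NN\Delta$ closed under predecessors in $\Gamma_A$. The dimension is a positive additive function on it, so $\Delta$ is not Dynkin. Thus $\Delta$ is Euclidean.

A nonperiodic regular component has the form $\ZZ\Delta$ with $\Delta$ acyclic \cite{Z}. If $\Delta$ is Euclidean, then its Coxeter transformation satisfies $(\Phi^h-1)^2=0$ for some $h\geq1$. So $|\tau^{ht}X|$ is a positive affine function of $t\in\ZZ$, hence constant. This contradicts Proposition \ref{tame}(i), and (i) is proved.

If $\Delta$ is infinite, then it has type $\mathbb A_\infty$, $\mathbb A_\infty^\infty$ or $\mathbb D_\infty$. Far enough along an infinite arm, the orbits are stable, have no nonstable neighbours and contain no simple module. This provides the modules $X_{ij}$.

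An oriented cycle of $\Gamma_A$ through a module $X$ of $\Gamma$ has to enter $\Gamma$ by an arrow $\tau^{-n}P\to Z$ with $P$ projective. Then $X$ is a successor in $\ZZ\Delta$ of a summand of $\rad P$. There are only finitely many such summands. Applying a high power of $\tau$ to the whole family, we may assume that $X_{00}$ is not a successor of any of them. Then the same holds for its predecessors $X_{i0}$.
\end{proof}

Combining (i), its dual, and the shape of the periodic components, we obtain the following description.

\begin{cor}\label{ends}
Let $A$ be a tame algebra with $\Gamma_A$ almost periodic. Then all regular components are stable tubes. All but finitely many modules in the nonregular components lie in a finite union of Euclidean ends and cylinders.
\end{cor}

\begin{prop}\label{slope}
Every Euclidean end and every cylinder is the union of finitely many sequences $(Z_t)_{t\geq0}$ of pairwise nonisomorphic modules with the following property. For each $F$ in $\cF$ there are integers $a(F)$ and $b(F)$ such that
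\[ |F(Z_t)|=a(F)\,t+b(F)\quad\text{for large }t. \]
The function $a$ is a sum of characters of generic modules. In particular, $a(F)=0$ for $F$ in $\cS$.
\end{prop}

\begin{proof}
The function $|F|$ is additive at all but finitely many modules. In a Euclidean end take the sequences $(\tau^{\pm ht}Z)_t$, with $h$ as in the preceding proof. In a cylinder, for $pj-qi$ large, the difference $|F(X_{i,j+1})|-|F(X_{ij})|$ depends only on $j$, and is therefore $q$-periodic in $j$. So we may take the sequences $(X_{i,j+qt})_t$. In both cases $a$ is a character vanishing on the simple functors, and (C) applies.
\end{proof}

For a stable tube $\sT$ of rank $r$ we use the sequences $(X_{i,j+rt})_t$. If $|F|$ is additive on all of $\sT$, then
\begin{equation}\label{mouth}
a(F)=\sum_{i=1}^r|F(X_{ii})|.
\end{equation}

\begin{prop}\label{positive}
Let $\sT$ be a stable tube, $F$ a functor in $\cS$, and $\omega$ a positive additive function on $\sT$. Then
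\[ \sum_{W\in\sT}c_W(F)\,\omega(W)\geq0, \]
and the inequality is strict if the support of $F$ in $\sT$ is infinite.
\end{prop}

\begin{proof}
Let $r$ be the rank of $\sT$. Since $a(F)=0$, the number $|F(X_{ij})|$ depends, for large $j-i$, only on the residues of $i$ and $j$ modulo $r$. By additivity it has the form $\alpha_i+\alpha'_j$. We may normalize so that $\min_i\alpha_i=0$, and then all $\alpha_i$ and $\alpha'_j$ are nonnegative.

Let $\rho_i$ be the characteristic function of the ray $\{X_{ij}\}_j$, and $\rho'_j$ that of the coray $\{X_{ij}\}_i$. On $\sT$ we have
\[ |F|=\sum_{i=1}^r\alpha_i\rho_i+\sum_{j=1}^r\alpha'_j\rho'_j+\varphi \]
with $\varphi$ finitely supported. By \eqref{mesh}, $\partial\rho_i$ is the characteristic function of $X_{ii}$, and $\partial\rho'_j$ is that of $X_{j+1,j+1}$. Moreover, $\sum_W\partial\varphi(W)\omega(W)=0$ because $\omega$ is additive. Hence the sum in question equals
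\[ \sum_{i=1}^r\alpha_i\,\omega(X_{ii})+\sum_{j=1}^r\alpha'_j\,\omega(X_{j+1,j+1}). \]
This number is nonnegative, and it vanishes only if $|F|=\varphi$ on $\sT$.
\end{proof}

The last proposition of this section links the stable tubes to the other components.

\begin{prop}\label{adjacent}
Let $A$ be a tame algebra. Let $X$ belong to a stable tube $\sT$ and $Y$ to a component $\sC$, and assume that $J(Y,X)\neq J^2(Y,X)$. Then the following statements hold.
\begin{enumerate}
\item There is a functor in $\cS$ which is supported on $\sT\cup\sC$ and has infinite support in $\sT$.
\item $\sC$ is not a stable tube.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a linear form $\xi$ on $\Hom_A(Y,X)$ which vanishes on $J^2(Y,X)$ but not on $J(Y,X)$. Let $F$ be the image of the corresponding morphism
\[ \Hom_A(Y,-)\to D\Hom_A(-,X). \]
Both functors are finitely presented, so $F$ is in $\cF$. A map $g:Y\to W$ gives a nonzero element of $F(W)$ exactly when $\xi(hg)\neq0$ for some $h:W\to X$. If $W$ lies outside $\sT\cup\sC$, then $hg\in J^2$ by (R1), and so $F(W)=0$. Thus $F$ is supported on $\sT\cup\sC$, and hence belongs to $\cS$.

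Take $f\in J(Y,X)$ with $\xi(f)\neq0$. By (R2), for each $n$ there are a composite $h$ of $n$ irreducible maps between modules of $\sT$, and a map $g$, with $\xi(hg)\neq0$. All modules on this path lie in the support of $F$. Long composites of radical maps between finitely many modules are zero, so the support of $F$ in $\sT$ is infinite. This proves (i).

If $\sC$ were a stable tube, possibly equal to $\sT$, then $F(DA)=0$. But \eqref{cW} gives $|F(DA)|=\sum_Wc_W(F)|W|$, and this sum is positive by Proposition \ref{positive}.
\end{proof}

\section{Almost periodicity}\label{sec3}

In this section we show that nilpotency of $J$ excludes the second case of Proposition \ref{shape}.

Let $g:X\to Y$ be an irreducible epimorphism with kernel $\iota:C\to X$. Recall from \cite[IV.1.7 and IV.1.8]{ASS} that $C$ is indecomposable and that the following alternative holds.
\begin{itemize}
\item[(W)] For every $h:C\to Z$, either $h$ factors through $\iota$, or $\iota$ factors through $h$.
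\end{itemize}
A \emph{ladder} is a sequence of almost split sequences
\[ 0\to X_j\xrightarrow{(g_j,u_j)}Y_j\oplus X_{j+1}\xrightarrow{(v_j,g_{j+1})}Y_{j+1}\to0,\qquad j\geq0, \]
with all $X_j$ and $Y_j$ indecomposable and $g_0$ surjective. Then every $g_j$ is surjective, and $u_j$ identifies the kernels of $g_j$ and $g_{j+1}$. We denote this common kernel by $C$, and its inclusions by $\iota_j:C\to X_j$. Two ladders are \emph{disjoint} if they have no module $X_j$ in common, up to isomorphism. We say that a module $V$ \emph{obstructs} the ladder if some map $C\to V$ does not factor through $\iota_0$.

\begin{prop}\label{ladder}
Assume that $J^n=0$. Then a module $V$ in $\mo A$ obstructs at most $n|V|$ members of any family of pairwise disjoint ladders.
\end{prop}

\begin{proof}
We begin with a remark on a single ladder. Let $Z$ be indecomposable and not isomorphic to any $X_j$. If $h:C\to Z$ factors through $\iota_0$, then it factors through every $\iota_j$. Indeed, any map $X_j\to Z$ factors through $(g_j,u_j)$, and $g_j\iota_j=0$.

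Now index the obstructed ladders by superscripts $m$. For each of them choose $c^m:C^m\to V$ not factoring through $\iota^m_0$. By (W), $\iota_0^m$ factors through $c^m$. Let $p(m)$ be the largest $p$ such that
\[ \iota_j^m\in J^p(V,X^m_j)\,c^m\quad\text{for some }j, \]
where $J^0$ denotes the ideal of all maps. Then $0\leq p(m)<n$. It suffices to show that a finite set $I$ of indices with a common value $p(m)=p$ has at most $|V|$ elements.

Composing with the maps $u^m_j$, we find $j_0$ and maps $b^m_j\in J^p(V,X_j^m)$, for $m\in I$ and $j\geq j_0$, such that
\[ b_j^mc^m=\iota_j^m\quad\text{and}\quad b^m_{j+1}=u_j^mb_j^m. \]
Let $l\neq m$ be in $I$. We claim that $b^l_jc^m$ factors through $\iota_0^m$ for large $j$. Otherwise it does so for no $j$, and (W) gives
\[ \iota_0^m\in\rad_A^{j-j_0}(X^l_{j_0},X^m_0)\,b^l_{j_0}c^m\quad\text{for all }j>j_0. \]
For large $j$ this power of the radical equals $J(X^l_{j_0},X_0^m)$. So $\iota_0^m\in J^{p+1}(V,X_0^m)c^m$, contrary to the definition of $p(m)$.

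Fix $j$ so large that the claim holds for all pairs in $I$. By the initial remark, $b_j^lc^m=r^{lm}\iota_j^m$ for some $r^{lm}:X_j^m\to X_j^l$. These maps are radical, because the ladders are disjoint. Hence the composite
\[ \bigoplus_{m\in I}C^m\xrightarrow{(c^m)}V\xrightarrow{(b^l_j)}\bigoplus_{l\in I}X_j^l \]
equals $(1+r)\circ\bigoplus_m\iota_j^m$ with $r$ radical, and is therefore injective. Thus $\bigoplus_mC^m$ embeds in $V$, and $I$ has at most $|V|$ elements.
\end{proof}

\begin{prop}\label{periodic}
Assume that $J$ is nilpotent. Then $\Gamma_A$ is almost periodic.
\end{prop}

\begin{proof}
Let $J^n=0$. The algebra $A$ is tame by \cite{KS}. Suppose that there are modules $X_{ij}$ as in Proposition \ref{shape}(ii). The number
\[ d_i=|X_{i-1,j}|-|X_{ij}| \]
is independent of $j\geq i$. It is nonzero, and it is positive exactly when the irreducible maps $X_{i-1,j}\to X_{ij}$ are surjective. Any such irreducible epimorphism starts a ladder, built from the sequences \eqref{mesh} with increasing $j$. Ladders with different indices $i$ are disjoint. So Proposition \ref{ladder} gives:
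\begin{itemize}
\item[$(*)$] For each $V$ in $\mo A$ the following holds for all but finitely many $i$. If $g:X_{i-1,j}\to X_{ij}$ is an irreducible epimorphism, then every map $\ker g\to V$ extends to $X_{i-1,j}$.
\end{itemize}
We reach a contradiction in three steps.

(a) \emph{We have $d_i>0$ for all $i\ll0$.} Let $P_1\to P_0\to X$ be a minimal projective presentation, and let $\nu$ be the Nakayama functor. Then
\[ |\tau X|=|\nu P_1|-|\nu P_0|+[X,A]. \]
For a simple module $S$ with injective envelope $I$, the projective cover of $S$ occurs $[X,S]$ times in $P_0$ and $[X,I/S]-[X,I]+[X,S]$ times in $P_1$. So $|\tau X|$ is a fixed integral combination of the numbers $[X,V']$, where $V'$ runs through the summands of
\[ V=A\oplus DA\oplus\soc DA\oplus(DA/\soc DA). \]
Apply $(*)$ to this module. If $i\ll0$ and $d_i>0$, then $\Hom_A(-,V)$ is exact on the sequence $0\to\ker g\to X_{i-1,j}\to X_{ij}\to0$. Therefore
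\[ d_{i-1}=|\tau X_{i-1,j}|-|\tau X_{ij}|=|\tau\ker g|\geq0, \]
and so $d_{i-1}>0$. Since the dimensions $|X_{i0}|$ are positive, $d_i>0$ holds for infinitely many $i\leq0$. This proves (a).

(b) \emph{There is a constant $d$ such that $0<d_i\leq d$ for infinitely many $i\leq0$.} The module $X_{i0}$ lies on no oriented cycle. So $\rad\End_A(X_{i0})\subseteq J$ by (R1), and Proposition \ref{socle} applies with $L=n$. Thus
\[ s(X_{i-1,-1})-s(X_{i0}) \]
is bounded above. None of the $X_{ij}$ is simple, so $s$ is additive on the sequences \eqref{mesh}. Hence $s(X_{i-1,0})-s(X_{i-1,-1})$ does not depend on $i\leq0$. It follows that $s(X_{i-1,0})-s(X_{i0})$ is bounded above. Consequently $|X_{i0}|=O(|i|)$, and (b) follows from (a).

(c) For the indices in (b), choose irreducible epimorphisms $g_i:X_{i-1,0}\to X_{i0}$. Their kernels are indecomposable of dimension at most $d$. If infinitely many of them are isomorphic to one module $C$, then $(*)$ fails for $V=C$, because the $g_i$ do not split. Otherwise, by Proposition \ref{tame}(i) and (a), we find $i$ such that $C=\ker g_i$ satisfies $\tau C\cong C$ and $d_l>0$ for all $l\leq i$.

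For any epimorphism $g:X\to Y$, the following conditions are equivalent.
\begin{itemize}
\item Some map $\ker g\to C$ does not extend to $X$.
\item $\Ext_A^1(g,C)$ is not injective.
\item $\underline{\Hom}_A(C,g)$ is not surjective.
\item $\Hom_A(C,g)$ is not surjective.
\end{itemize}
The second and third are equivalent by the Auslander-Reiten formula and $\tau^{-1}C\cong C$. The last two are equivalent because maps from projective modules lift along $g$.

These conditions hold for $g_i$. Suppose that they hold for an irreducible epimorphism $g:X_{l-1,j}\to X_{lj}$ with $l\leq i$. Let $g':X_{l-2,j-1}\to X_{l-1,j-1}$ represent $\tau g$. Then $g'$ is irreducible, and it is surjective since $d_{l-1}>0$. As $\tau$ is an equivalence of stable categories, $\overline{\Hom}_A(C,g')$ is not surjective. So $\Hom_A(C,g')$ is not surjective either, and the conditions hold for $g'$. By induction, $(*)$ fails for $V=C$. This is the desired contradiction.

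Thus every left stable component without periodic modules has finitely many $\tau$-orbits. By Proposition \ref{shape}(i) it lies in a nonregular component, so there are only finitely many such components. Every nonperiodic orbit lies in one of them or contains a projective module.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}

Assume that $J$ is nilpotent. Then $A$ is tame, and $\Gamma_A$ is almost periodic by Proposition \ref{periodic}. By Corollary \ref{ends}, all regular components are stable tubes. In view of Proposition \ref{tame}(iii), we have to bound the number of generic modules.

For $X$ in $\mo A$, let $\mathbf d_X$ be its dimension vector. Let $\mathbf g_X=[P_0]-[P_1]$ be the class of its minimal projective presentation. Both are vectors in $\ZZ^N$, where $N$ is the number of simple modules. With the standard scalar product, we have \cite[Section IV.4]{ARS}
\[ [X,M]-[M,\tau X]=\langle\mathbf g_X,\mathbf d_M\rangle. \]
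Let $G$ be generic, with associated modules $M_\lambda$. There is an infinite set of $\lambda$ for which $\tau M_\lambda\cong M_\lambda$, and on which the two vectors of $M_\lambda$ take constant values $\mathbf d_G$ and $\mathbf g_G$. Apply the above formula to the pairs $(X,M_\lambda)$ and $(M_\lambda,\tau X)$, and add. This gives
\begin{equation}\label{flux}
\chi_G(X)-\chi_G(\tau X)=\langle\mathbf g_X,\mathbf d_G\rangle+\langle\mathbf g_G,\mathbf d_{\tau X}\rangle.
\end{equation}

Consider the periodic left stable components which lie in nonregular components of $\Gamma_A$. There are finitely many of them. Let $\Omega$ be a finite set of modules consisting of
\begin{itemize}
\item one module from each nonperiodic $\tau$-orbit of $\Gamma_A$,
\item all modules of the finite periodic components just mentioned,
\item one mouth module of each infinite periodic component just mentioned.
\end{itemize}
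We claim that $A$ has at most $2N+|\Omega|$ generic modules.

Suppose that there are more. Then we find a nontrivial rational combination $\chi=\sum_Gz_G\chi_G$ such that
\[ \sum_Gz_G\mathbf d_G=0,\qquad\sum_Gz_G\mathbf g_G=0,\qquad\chi(X)=0\ \text{ for }X\in\Omega. \]
By \eqref{flux}, $\chi$ is constant on $\tau$-orbits. It is also additive on all almost split sequences. We show that $\chi(X)=0$ for all $X$ in $\ind A$.

By the choice of $\Omega$, the function $\chi$ vanishes on all nonperiodic modules and on the finite periodic components. Consider one of the infinite periodic components used to define $\Omega$. Then $\chi$ vanishes on its mouth. An almost split sequence ending at distance $l$ from the mouth has as middle terms one module at distance $l+1$, at most one at distance $l-1$, and possibly some nonperiodic modules. By induction on $l$, $\chi$ vanishes on the whole component. Thus $\chi$ vanishes on all nonregular components of $\Gamma_A$.

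Now let $\sT$ be a stable tube and $X$ a module in $\sT$. We have $J(A,X)=\Hom_A(A,X)\neq0$. If $J(-,X)=J^2(-,X)$, then $J(-,X)=J^n(-,X)$ for all $n$, which is impossible. So $J(Y,X)\neq J^2(Y,X)$ for some $Y$ in $\ind A$. By Proposition \ref{adjacent}, the component $\sC$ of $Y$ is nonregular, and there is a functor $F$ in $\cS$ supported on $\sT\cup\sC$ with infinite support in $\sT$.

On $\sT$ the function $\chi$ is additive and $\tau$-invariant. So it equals $\kappa\cdot\ql$ for some rational number $\kappa$, where $\ql$ is the quasi-length. The coefficients $c_W(F)$ vanish outside $\sT\cup\sC$, and $\chi$ vanishes on $\sC$. Hence
\[ 0=\chi(F)=\kappa\sum_{W\in\sT}c_W(F)\ql(W). \]
The last sum is positive by Proposition \ref{positive}, so $\kappa=0$.

We have shown that $\chi=0$. This contradicts the linear independence of the characters $\chi_G$, and Theorem \ref{thm1} follows. \qed

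\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec5}

The implication (i)$\Rightarrow$(ii) of Theorem \ref{thm2} is given by Theorem \ref{thm1} and Proposition \ref{periodic}. From now on we assume that $A$ is domestic and representation-infinite, and that $\Gamma_A$ is almost periodic. Let $\chi$ be the sum of the finitely many characters $\chi_G$ with $G$ generic. Then $\cS$ is the kernel of $\chi$, and every $F$ in $\cF$ has length at most $\chi(F)$ in $\cF/\cS$.

Fix finitely many Euclidean ends and cylinders as in Corollary \ref{ends}. Cover them, and also each stable tube, by sequences as in Proposition \ref{slope}. In this way each component is covered, up to finitely many modules, by finitely many sequences.

Let $F$ be in $\cS$. On all but finitely many stable tubes $|F|$ is additive, and on these tubes $F$ vanishes by \eqref{mouth}. So $F$ is supported on finitely many components. Along each of the chosen sequences, $|F|$ is eventually equal to a constant $b(F)$. Let $\beta(F)$ be the sum of these constants over all sequences. Then $\beta:\cS\to\NN$ is additive on short exact sequences, and $\beta(F)=0$ exactly when $F$ has finite length. We also see that $|F|$ is bounded on $\ind A$.

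\begin{proof}[Proof of Theorem \ref{thm3}]
A functor $F$ in $\cS$ has length at most $\beta(F)$ in $\cF/\cF_0$. So $\cS\subseteq\cF_1$, and $\KG(A)\leq2$. The value $0$ occurs only for representation-finite algebras \cite{Au}, and the value $1$ never occurs \cite{He,Kr}. This proves (i).

The first part of (ii) is contained in Corollary \ref{ends}. For the second part, recall that the simple objects of the length category $\cF/\cS$ correspond to the generic modules $G$, and have endomorphism rings $\End_A(G)/\rad\End_A(G)\cong K(x)$ (see \cite{CB4,Kr}). Represent the endomorphisms $1$ and $x$ of their direct sum by two morphisms $f,g:R'\to R$ in $\cF$. Then $\chi_G(R)=\chi_G(R')=1$ for all generic $G$. For $(\lambda,\mu)\neq(0,0)$, the cokernel $T_{\lambda\mu}$ of $\lambda f+\mu g$ lies in $\cS$.

The functors $T_{\lambda\mu}$ have presentations with the same modules $U_0$ and $U_1$. So there is a number $d$ such that the coefficients $c_W$ of $R$, $R'$ and all $T_{\lambda\mu}$ vanish for $|W|>d$.

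Suppose that a stable tube contains no module of dimension at most $d$, and let $Z$ be the direct sum of its mouth modules. The character $a$ of this tube is a nonzero sum of characters of generic modules. So \eqref{mouth} gives
\[ |R'(Z)|=|R(Z)|>0\quad\text{and}\quad T_{\lambda\mu}(Z)=0\ \text{ for all }(\lambda,\mu)\neq(0,0). \]
Then $\det(\lambda f_Z+\mu g_Z)$ is a binary form of positive degree without nontrivial zeros. This is impossible over $K$. So every stable tube contains a module of dimension at most $d$, and Proposition \ref{tame}(i) completes the proof.
\end{proof}

It remains to show that $J$ is nilpotent. Let $\cV$ be the finite set formed by the borders of the chosen Euclidean ends and cylinders in the nonregular components, together with the remaining modules of these components which lie in no chosen end or cylinder.

\begin{prop}\label{replace}
Let $X$ be a module in a nonregular component, $h\in J(W,X)$, $g\in J(X,Y)$, and $F$ a functor in $\cS$. Then $F(gh)$ is a sum of maps $F(g'h')$ with $h'\in J(W,V)$, $g'\in J(V,Y)$ and $V\in\cV$.
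\end{prop}

\begin{proof}
We may assume that $X$ lies in a Euclidean end or in a cylinder. In a left Euclidean end, apply (R2) repeatedly to $g$. Every sufficiently long path starting at $X$ meets the border, so $gh$ itself is a sum of the required form. A right Euclidean end is treated dually.

Let $X=X_{ab}$ lie in a cylinder. Choose $B\geq1$ bounding $|F|$ on $\ind A$, and put $n=B\max(p,q)$. We work with the index pairs $(i,j)$ of the cylinder which satisfy $i\geq a-n$. Choose irreducible maps on the arrows between these pairs so that all sequences \eqref{mesh} are almost split. This is done mesh by mesh, from left to right, by taking cokernels of minimal left almost split maps. Any two paths with the same initial and final index pairs then have the same composite, up to sign.

Apply (R2) repeatedly to $h$, stopping at the border or when the first index reaches $a-n$. Likewise apply (R2) to $g$, stopping at the border or when the second index reaches $b+n$. Both procedures terminate. They express $gh$ as a sum of terms of the required form and of terms $g''\pi h''$, where $\pi$ is the composite along a path from $(a-n,j)$ to $(i,b+n)$ with $j\leq b$ and $i\geq a$.

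The whole rectangle $[a-n,a]\times[b,b+n]$ consists of index pairs of the cylinder. So we may compute $\pi$ along a path through the pairs
\[ (a-n+tp,\;b+tq),\qquad 0\leq t\leq B. \]
They all index the same module $Z$. Thus $\pi$ factors through a product of $B$ radical endomorphisms of $Z$. Since $|F(Z)|\leq B$, this product acts as zero on $F(Z)$, and $F(\pi)=0$.
\end{proof}

\begin{prop}\label{uniform}
There is a number $m$ such that $F(f)=0$ for all $F$ in $\cS$ and all $f$ in $J^m$.
\end{prop}

\begin{proof}
We first show that each $F$ in $\cS$ is annihilated by some power of $J$. Let $X$ and $Y$ be indecomposable, $x\in F(X)$ and $f\in J(X,Y)$, with $F(f)x\neq0$. Let $U\supseteq U'$ be the subfunctors generated by $x$ and by $F(f)x$. If $U/U'$ had finite length, then $\rad^nU\subseteq U'\subseteq\rad^{n+1}U$ for some $n$. This would give $U'=\rad U'$, which is impossible for a nonzero finitely generated functor. Hence $\beta(U')<\beta(U)$. It follows that $J^{\beta(F)+1}$ annihilates $F$.

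Let $F\neq0$, and let $r$ be the largest number such that $J^r$ does not annihilate $F$. Choose maps
\[ X_0\xrightarrow{f_1}X_1\xrightarrow{f_2}\cdots\xrightarrow{f_r}X_r \]
in $J$, between indecomposable modules, with $F(f_r\cdots f_1)\neq0$. Applying Proposition \ref{replace} to $X_1,\dots,X_{r-1}$ in turn, we may assume that each of these modules lies in $\cV$ or in a stable tube.

By the maximality of $r$, no $f_i$ belongs to $J^2$. By Proposition \ref{adjacent}(ii), two consecutive modules of the chain cannot both lie in stable tubes. So at least $(r-2)/2$ of the modules $X_i$, counted with repetitions, lie in $\cV$. They are connected by radical maps with nonzero composite. Thus $r\leq2\ell+2$, where $\ell$ is the Loewy length of $\End_A(\bigoplus_{V\in\cV}V)$. We may take $m=2\ell+3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We have to prove that (ii) implies (i). If $A$ is representation-finite, then $J=0$. Otherwise the standing assumptions of this section hold, and we take $m$ as in Proposition \ref{uniform}.

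Let $f_i\in J(X_{i-1},X_i)$, $1\leq i\leq r$, be maps between indecomposable modules with nonzero composite. Choose $x_0:A\to X_0$ such that all maps $x_i=f_i\cdots f_1x_0$ are nonzero. Let $U_i$ be the subfunctor of $\Hom_A(A,-)$ generated by $x_i$. Then $U_0\supseteq U_1\supseteq\cdots\supseteq U_r$. Moreover $x_i\notin U_{i+1}(X_i)$, since otherwise $x_i$ would be fixed by a radical endomorphism of $X_i$.

Suppose that $\chi(U_i)=\chi(U_{i+m+1})$ for some $i$. Then $F=U_i/U_{i+m+1}$ lies in $\cS$. The map $f_{i+m}\cdots f_{i+1}\in J^m$ sends the class of $x_i$ to the nonzero class of $x_{i+m}$. This contradicts Proposition \ref{uniform}. So $\chi(U_i)$ drops at least once in every $m+1$ steps. Since $0\leq\chi(U_i)\leq\chi(A)$, we obtain
\[ r<(m+1)(\chi(A)+1). \]
Therefore $J$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
If all components are generalized standard, then each is almost periodic and all but finitely many are stable tubes \cite{S1}. So $\Gamma_A$ is almost periodic. If $\Gamma_A$ has a separating family and $A$ is domestic, then $\Gamma_A$ is almost periodic by \cite[Theorem 1.10]{MS}. In both cases Theorems \ref{thm2} and \ref{thm3} apply.
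\end{proof}

We close by noting that neither condition in Theorem \ref{thm2}(ii) implies the other.

\begin{ex}
Let $A$ be a tubular algebra. Then $\Gamma_A$ consists of a postprojective component, a preinjective component, and ray and coray tubes, almost all of them stable. So $\Gamma_A$ is almost periodic, although $A$ is not domestic.

On the other hand, Schr\"oer \cite{Sc2} constructed domestic string algebras of every Krull-Gabriel dimension $n\geq2$. For $n\geq3$, Theorems \ref{thm2} and \ref{thm3} show that their infinite radical is not nilpotent and that they have infinitely many nonperiodic $\tau$-orbits.
\end{ex}

\end{document}
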